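\documentclass[12pt]{amsart}
\usepackage{amssymb}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\Int}{\operatorname{int}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}

\begin{document}
\title[Polynomial hulls of disjoint balls]{Twenty disjoint balls whose union is not polynomially convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer in the negative the question, going back to Kallin's three spheres theorem, whether every finite union of pairwise disjoint closed balls in $\C^n$ is polynomially convex. Our example consists of twenty balls in $\C^2$. We also find, up to an absolute factor, the distance between centres which forces polynomial convexity in all dimensions: for balls of radius $\rho$ centred in the unit ball it is $\sqrt{\rho/\log(1/\rho)}$.
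\end{abstract}

\maketitle

\section{Introduction}

Let $B(a,r):=\{q\in\C^n:\|q-a\|\leq r\}$ be the closed Euclidean ball with centre $a$ and radius $r$, and put $B:=B(0,1)$. The {\sl polynomial hull} of a compact set $K\subset\C^n$ is
\[
\hull(K):=\{q\in\C^n: |f(q)|\leq \max_K|f| \hbox{ for every polynomial } f\},
\]
and $K$ is {\sl polynomially convex} if $\hull(K)=K$. By the Oka--Weil theorem, a finite union of pairwise disjoint closed balls is polynomially convex exactly when holomorphic functions, prescribed independently near each ball, can always be approximated on all the balls by a single polynomial.

For $n=1$ every such union is polynomially convex, by Runge's theorem. In any dimension the same is true for two balls, which are separated by a linear function.

In 1965 E. Kallin \cite{Kallin} proved that the union of three disjoint closed balls is polynomially convex, and showed that this fails for three polydiscs. Counterexamples with other convex sets are due to A. M. Kytmanov and G. Khudaiberganov \cite{KK}, who used ellipsoids, and to J.-P. Rosay \cite{Rosay}. For round balls the results have been positive. Khudaiberganov \cite{Kh} proved polynomial convexity for any finite number of disjoint balls with centres in $\R^n$ (see also \cite{SC}), and S. Nemirovski \cite{Nem} proved that every finite disjoint union of closed balls is rationally convex. We refer to \cite{Stout} for background. This leaves two questions:
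\begin{itemize}
\item[Q1)] Is every finite union of pairwise disjoint closed balls in $\C^n$ polynomially convex?
\item[Q2)] If not, how far apart must the balls be for polynomial convexity to hold regardless of their number?
\end{itemize}

Our main result answers Q1. We know of no earlier counterexample with any finite number of balls, although the account above may miss very recent work.

\begin{theorem}\label{main}
Let $R:=1.6\cdot10^{-5}$ and
\[
p_j:=\big(\sqrt{1-10^{-8}},\ 10^{-4}e^{2\pi ij/19}\big)\in\C^2,\qquad j=1,\dots,19.
\]
If $\rho<R$ is close enough to $R$, then the twenty balls $B$ and $B((1+R)p_j,\rho)$, $j=1,\dots,19$, are pairwise disjoint and their union is not polynomially convex.
\end{theorem}

The same centres and radii give a counterexample in $\C^n\supset\C^2$ for every $n\geq2$. We do not decide the case of four balls (see Remark \ref{open}).

To state the answer to Q2, set
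\[
\delta(\rho):=\sqrt{\frac{\rho}{\log(1/\rho)}}.
\]

\begin{theorem}\label{sharp}
There is an absolute constant $\rho_0>0$ such that the following holds for all $n\geq2$ and $0<\rho<\rho_0$, with $\delta=\delta(\rho)$.
\begin{enumerate}
\item If $a_1,\dots,a_N\in B$ have mutual distances at least $20\,\delta$, and $r_1,\dots,r_N\leq\rho$, then $\bigcup_jB(a_j,r_j)$ is polynomially convex.
\item There are points $a_1,\dots,a_N\in\partial B$, with mutual distances at least
\[
d:=\frac{\delta}{5000}\Big(\frac{\rho}{\delta}\Big)^{\frac1{2n-2}},
\]
such that the hull of $\bigcup_jB(a_j,\rho)$ contains $B$. If $n\geq\log(1/\rho)$, then $d\geq10^{-4}\delta$.
\end{enumerate}
\end{theorem}

Thus, as a condition independent of the dimension, (1) is optimal up to the constant, logarithm included. Moreover $d/\rho\to\infty$ as $\rho\to0$, uniformly in $n$. So already in $\C^2$ there are counterexamples made of congruent balls whose mutual distances are arbitrarily large compared with their radius.

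The proof of Theorem \ref{sharp}(1) uses an idea from the paper of L. Arosio, F. Bracci and E. F. Wold \cite{ABW}. They show that a bounded, smooth, strongly pseudoconvex Runge image of the ball has polynomially convex closure exactly when it is the first member of a filtering Loewner chain which fills $\C^n$. The passage from the chain to polynomial convexity rests on a theorem of Docquier and Grauert \cite{DG}. We apply the same test to a union of balls, and try to build a chain of Stein open sets by inflating one large ball. When the large ball crosses a small one, pseudoconvexity forces us to add a web along the intersection. If different webs never meet, the chain exists, and this gives Theorem \ref{sharp}(1). The counterexamples exploit the opposite situation: the webs overlap so much that they support one another, and they persist after the balls are separated.

The web is computed in Section \ref{two}. The counterexamples are constructed in Section \ref{nontrivial}, and the chain in Section \ref{chains}. Section \ref{examples} contains some consequences and describes what is left open.

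\section{Two balls and their hull}\label{two}

Let $n\geq2$ and let $p\in\C^n$ be a unit vector. We write points as $q=zp+w$, where $z=\langle q,p\rangle$ and $w\perp p$. Let
\[
B':=B(cp,r),\qquad 0<r<1,\quad 1-r<c<1+r.
\]
The set $B\cup B'$ is invariant under rotations of $w$. Hulls of such sets are classically described, after Hartogs, by subharmonic minorants. In the present case the minorant can be written down.

The boundaries of the discs $D:=\{|z|<1\}$ and $D':=\{|z-c|<r\}$ meet at two points $e^{\pm i\beta}$, where $0<\beta<\pi/2$ because $r<1$. Let $\gamma\in(0,\pi)$ be the angle at $e^{i\beta}$ of the triangle with vertices $0,c,e^{i\beta}$. The law of sines gives
\begin{equation}\label{sines}
\frac{r}{\sin\beta}=\frac{c}{\sin\gamma}=\frac1{\sin(\beta+\gamma)}.
\end{equation}
In particular $\sin\beta\leq r$. Put
\[
\Lambda(z):=\frac{e^{-i\beta}}{\sin\beta}\,(z-e^{i\beta})\,\overline{(z-e^{-i\beta})}.
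\]
Expanding the product we find
\begin{equation}\label{ReIm}
\Im\Lambda=1-|z|^2,\qquad -\Re\Lambda=\frac{(1-\cos\beta)(1+|z|^2)-|z-1|^2}{\sin\beta}.
\end{equation}
On the simply connected domain $G:=D\cup D'$, let $\theta$ be the continuous argument of $\Lambda$ which takes values in $(0,\pi)$ on $D$. From \eqref{sines} and \eqref{ReIm}, comparing the coefficients of $|z|^2$, $\Re z$ and $1$, we get
\begin{equation}\label{radii}
1-|z|^2=|\Lambda|\sin\theta,\qquad r^2-|z-c|^2=r|\Lambda|\sin(\theta-\gamma).
\end{equation}
Hence $D=\{0<\theta<\pi\}$ and $D'=\{\gamma<\theta<\pi+\gamma\}$. The functions $\log|\Lambda|$ and $\theta$ are harmonic on $G$, and the level sets of $\theta$ are circular arcs with endpoints $e^{\pm i\beta}$.

Define $L>0$, $\varphi\in(0,\pi/2)$ and $\theta_0$ by
\[
L:=\frac{\log(1/r)}{\gamma}=\cot\varphi,\qquad \theta_0:=\pi-\varphi,
\]
and let
\[
k(\theta):=\begin{cases}
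\log\sin\theta, & 0<\theta\leq\theta_0,\\
\log\sin\varphi-L(\theta-\theta_0), & \theta_0\leq\theta\leq\theta_0+\gamma,\\
\log(r\sin(\theta-\gamma)), & \theta_0+\gamma\leq\theta<\pi+\gamma.
\end{cases}
\]
The middle piece is a common tangent of the other two, so $k$ is concave and of class $\mathcal C^1$. Comparing derivatives shows that $k\geq\log\sin\theta$ on $(0,\pi)$ and $k\geq\log(r\sin(\theta-\gamma))$ on $(\gamma,\pi+\gamma)$.

\begin{definition}
Let $V:=\{z\in G:\theta_0<\theta(z)<\theta_0+\gamma\}$. The {\sl web} of $B'$ is the open set
\[
W:=\{zp+w: z\in V,\ \|w\|^2<|\Lambda(z)|e^{k(\theta(z))}\}.
\]
The {\sl rim} of $B'$ is the compact set
\[
E:=\{zp+w\in B': z\in G,\ \theta(z)=\theta_0+\gamma\}\cup\{e^{i\beta}p,\ e^{-i\beta}p\}.
\]
\end{definition}

\begin{proposition}\label{web}
With the notation above:
\begin{enumerate}
\item $W\subset\hull(B\cup E)$;
\item $\hull(B\cup B')=B\cup B'\cup\overline W$;
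\item $\hull(B\cup B')\setminus B\subset B\big(cp,\ 2r+\sqrt{2\pi}\,\delta(r)\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each affine function $\ell:\R\to\R$, the function $\log|\Lambda|+\ell(\theta)$ is harmonic on $G$. So there is a nowhere vanishing $g_\ell\in\mathcal O(G)$ with $|g_\ell|^2=|\Lambda|e^{\ell(\theta)}$. It tends to $0$ at $e^{\pm i\beta}$, because $\theta$ is bounded. Write $g:=g_\ell$ when $\ell$ is the middle piece of $k$.

(1) For $v\perp p$ with $\|v\|\leq1$, the map $z\mapsto zp+g(z)v$ is holomorphic on $V$ and continuous on $\overline V$. By \eqref{radii} it sends the arc $\theta=\theta_0$ into $B$, and the rest of $\partial V$ into $E$. By the maximum principle its image lies in $\hull(B\cup E)$. These images cover $W$.

(2) One inclusion follows from (1). For the other, let $K_\mu$ be the image of $B\cup B'$ under the homothety of ratio $\mu<1$ about a common interior point of the two balls. Its projection to the $z$-plane is a compact subset of $G$. Since $G$ is simply connected, the same is true for $\hull(K_\mu)$.

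Let $\ell\geq k$ be affine and let $v\perp p$ be a unit vector. By \eqref{radii} we have $|\langle w,v\rangle/g_\ell(z)|\leq1$ on $K_\mu$. By Runge's theorem applied to $1/g_\ell$, this inequality holds on $\hull(K_\mu)$ too. Since $k$ is the infimum of its affine majorants, $\|w\|^2\leq|\Lambda|e^{k(\theta)}$ on $\hull(K_\mu)$. Hence $\hull(K_\mu)\subset B\cup B'\cup\overline W$. Hulls commute with homotheties, so we conclude by letting $\mu\to1$.

(3) Let $z\in D$ and $\theta(z)\geq\theta_0$. Then $\Re\Lambda\leq0$, that is, $2\Re z\geq(1+|z|^2)\cos\beta$. Therefore
\[
|z-\cos\beta|^2-\sin^2\beta\leq(|z|^2-1)\sin^2\beta\leq0 .
\]
Since $\cos\beta\in D'$, it follows that $|z-c|\leq2r$. It also follows that
\[
|\Lambda(z)|=\frac{|(z-\cos\beta)^2+\sin^2\beta|}{\sin\beta}\leq2\sin\beta\leq 2r.
\]
Thus $|z-c|\leq 2r$ on all of $\overline V$, and on the arc $\theta=\theta_0$ we have
\[
|g|^2\leq2r\sin\varphi\leq 2r/L\leq2\pi\,\delta(r)^2.
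\]
On the other boundary arc of $V$ we have $|g|^2\leq r^2\leq2\pi\,\delta(r)^2$. So $|g|\leq\sqrt{2\pi}\,\delta(r)$ on $V$, and (3) follows from (2).
\end{proof}

For small $r$ the web extends much farther than $B'$ itself in the complex tangential directions:

\begin{corollary}\label{cap}
Let $r\leq e^{-2}$ and let $p,q\in\partial B$ satisfy
\[
|1-\langle q,p\rangle|\leq r/2,\qquad 1-|\langle q,p\rangle|^2\leq\delta(r)^2/8.
\]
Then $q$ is an interior point of $\hull(B\cup B(p,r))$.
\end{corollary}

\begin{proof}
Here $c=1$, so $1-\cos\beta=r^2/2$ and $\gamma=(\pi-\beta)/2\in(1,\pi/2)$. Hence $1<L<\log(1/r)$ and $\varphi<\pi/4<\gamma$.

Let $z=\langle q,p\rangle$. If $|z|=1$, then $q=zp$ is interior to $B(p,r)$. If $|z|<1$, then \eqref{ReIm} gives $-\Re\Lambda\geq r/4$, while $0<L\Im\Lambda\leq r/8$. Thus $\cot\theta<-L$, so that $\theta_0<\theta<\pi<\theta_0+\gamma$. Since $\log\sin\theta$ is strictly concave,
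\[
\|w\|^2=1-|z|^2=|\Lambda|\sin\theta<|\Lambda|e^{k(\theta)}.
\]
Hence $q$ lies in the open set $W$.
\end{proof}

\section{Disjoint balls with nontrivial hull}\label{nontrivial}

Both constructions use an auxiliary compact set, which is then discarded by means of the following form of the maximum principle.

\begin{lemma}\label{discard}
Let $K,Z\subset\C^n$ be compact sets such that $Z\subset K\cup\Int\hull(K\cup Z)$. Then $\hull(K)=\hull(K\cup Z)$.
\end{lemma}

\begin{proof}
Let $f$ be a nonconstant polynomial. The maximum of $|f|$ on $\hull(K\cup Z)$ is attained at some point of $K\cup Z$. This point is not interior to the hull, because $f$ is an open map. So it belongs to $K$.
\end{proof}

We now fix the data for Theorem \ref{main}. Indices are taken modulo $19$. Let
\[
s:=10^{-4},\qquad \beta:=s^2,\qquad r:=R/2=8\cdot10^{-6},\qquad c:=\cos\beta+\sqrt{r^2-\sin^2\beta}.
\]
The balls $B_j:=B((1+R)p_j,R)$ touch $B$ from outside. The auxiliary balls $B_j':=B(cp_j,r)$ overlap $B$, and since $|c-e^{i\beta}|=r$, the number $\beta$ has the meaning it had in Section \ref{two}. Let $W_j$ and $E_j$ be the web and the rim of $B'_j$.

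The rim $E_j$ leaves $B_j$ only near its two endpoints $e^{\pm i\beta}p_j$. The next proposition says that these two ends are caught by the neighbouring webs. This is possible because $\langle p_j,p_{j+1}\rangle$ is not real.

\begin{proposition}\label{ring}
For every $j$ one has $E_j\subset\Int B_j\cup W_{j-1}\cup W_{j+1}$.
\end{proposition}

\begin{proof}
By \eqref{sines}, $\sin(\beta+\gamma)\leq0.00125$, and $\beta+\gamma>\pi/2$ because $c>\cos\beta$. Hence $3.14<\gamma<\pi$. Since $\log(1/r)=11.7360\ldots$, $\sin\varphi=(1+L^2)^{-1/2}$ and $\varphi\cot\varphi\leq1-\varphi^2/3$, we obtain
\begin{equation}\label{constants}
3.735<L<3.738,\qquad \sin\varphi>0.2584,\qquad L\varphi<0.978 .
\end{equation}

Let $q=zp_j+w\in E_j\setminus\Int B_j$, with $w\perp p_j$. We first locate $q$. Put $\eta:=\|q\|^2-1$. The conditions $q\in B_j'$ and $q\notin\Int B_j$ read
\[
\eta\leq2c(\Re z-\cos\beta),\qquad \eta\geq2(1+R)(\Re z-1).
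\]
Eliminating $\Re z$ gives $(1+R-c)\eta\leq c(1+R)\beta^2$. As $c<1+r$,
\begin{equation}\label{eta}
\eta\leq(1+R)^2\beta^2/r<0.00126\,\beta.
\end{equation}
On the rim, \eqref{radii} gives
\[
|z|^2-1=|\Lambda(z)|\sin(\varphi+\pi-\gamma)\geq|\Lambda(z)|\sin\varphi,\qquad \|w\|^2\leq r|\Lambda(z)|\sin\varphi .
\]
Consequently
\begin{equation}\label{small}
0\leq|z|^2-1\leq\eta,\qquad |\Lambda(z)|<0.0049\,\beta,\qquad \|w\|\leq\sqrt{r\eta}<1.01\cdot10^{-4}s .
\end{equation}
The product of the two distances $|z-e^{\pm i\beta}|$ equals $|\Lambda(z)|\sin\beta$, and their sum is at least $2\sin\beta$. So the smaller one is less than $0.0049\,\beta$. The larger one then exceeds $1.99\sin\beta$, and therefore the smaller one is in fact less than $0.0025\,\beta$.

Assume that $|z-e^{i\beta}|<0.0025\,\beta$. We prove that $q\in W_{j+1}$. In the other case, the complex conjugate computation gives $q\in W_{j-1}$.

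Write $q=\zeta p_{j+1}+w'$ with $w'\perp p_{j+1}$. We have
\[
A:=\langle p_j,p_{j+1}\rangle=1-\beta\,(1-e^{-2\pi i/19}).
\]
The component of either of the vectors $p_j,p_{j+1}$ orthogonal to the other has length
\[
b:=\sqrt{1-|A|^2}=2s\sqrt{1-\beta}\,\sin(\pi/19)=(0.32918\ldots)\,s.
\]
The number $\|w'\|$ differs from $|z|b$ by at most $\|w\|$. By \eqref{small} it lies between $0.3290\,s$ and $0.3293\,s$. Since $1-|\zeta|^2=\|w'\|^2-\eta$, we get from \eqref{eta}
\begin{equation}\label{depth}
\|w'\|^2<0.1085\,\beta,\qquad 0.1069\,\beta<1-|\zeta|^2<0.1085\,\beta .
\end{equation}
Next, $\zeta=zA+\langle w,p_{j+1}\rangle$, and
\[
|e^{i\beta}A-1|\leq\beta\,|i-1+e^{-2\pi i/19}|+\beta^2<0.6775\,\beta .
\]
It follows that
\[
|\zeta-1|<0.6775\,\beta+0.0025\,\beta+b\|w\|<0.681\,\beta.
\]
By \eqref{ReIm},
\begin{equation}\label{X}
X:=|\Lambda(\zeta)|\geq-\Re\Lambda(\zeta)>(0.9999-0.681^2)\,\beta>0.536\,\beta .
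\end{equation}
Thus $\zeta\in D$ and $\theta(\zeta)=\pi-\psi$ with $0<\psi<\pi/2$. Moreover
\[
\sin\psi=(1-|\zeta|^2)/X<0.21<\sin\varphi.
\]
Hence $\theta_0<\theta(\zeta)<\pi<\theta_0+\gamma$, that is, $\zeta\in V$.

Finally, $\psi\geq\sin\psi>0.1069\,\beta/X$, so \eqref{constants} yields
\[
|\Lambda(\zeta)|e^{k(\theta(\zeta))}=X\sin\varphi\;e^{L\psi-L\varphi}>0.2584\,X\exp\Big(\frac{0.399\,\beta}{X}-0.978\Big).
\]
The right-hand side increases with $X$ for $X\geq0.399\,\beta$, and at $X=0.536\,\beta$ it exceeds $0.1096\,\beta$. By \eqref{depth} and \eqref{X} it is therefore larger than $\|w'\|^2$. Hence $q\in W_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The centres $(1+R)p_j$ have mutual distances greater than $2s\sin(\pi/19)>2R$. So the twenty balls are pairwise disjoint whenever $\rho<R$. Let $K$ be their union, and let $Z:=\bigcup_jE_j$.

By Proposition \ref{ring}, the compact set $E_j\setminus(W_{j-1}\cup W_{j+1})$ lies in $\Int B_j$. Hence it lies in $K$ if $\rho$ is close to $R$. By Proposition \ref{web}(1), the open sets $W_j$ lie in $\hull(K\cup Z)$. Thus Lemma \ref{discard} applies, and $W_j\subset\hull(K)$.

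Since $\theta(1)=\pi$, we have $1\in V$, so $W_j$ is a neighbourhood of $p_j$. But $K$ contains no point $q$ with $1<\|q\|<1+R-\rho$. Therefore $\hull(K)\neq K$.
\end{proof}

In the second construction the large ball is itself auxiliary. We cover its whole boundary by webs, and we allow several large balls for use in Section \ref{examples}.

\begin{proposition}\label{cover}
Let $n\geq2$, let $Z\subset\C^n$ be a union of $J$ closed balls of radius $1$, let $\rho\leq e^{-2}$, and put $\delta=\delta(\rho)$. Then there are points $a_1,\dots,a_N$ on the $J$ boundary spheres, with mutual distances at least
\[
d:=\frac{\delta}{5000}\Big(\frac{\rho}{J\delta}\Big)^{\frac1{2n-2}},
\]
such that $Z\subset\hull\big(\bigcup_jB(a_j,\rho)\big)$.
\end{proposition}

\begin{proof}
Note that $\delta^2\leq\rho\leq\delta$. Put $\varepsilon:=\delta/10$ and $m:=\lceil8\pi/\rho\rceil\leq26/\rho$. Choose a maximal family of circles $\{e^{it}b_l:t\in\R\}\subset\partial B$ with mutual distances at least $\varepsilon$. On each circle {\sl mark} $m$ equally spaced points. The {\sl candidates} of a marked point $b$ are the unit vectors
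\[
a=\sqrt{1-\|v\|^2}\,b+v,\qquad v\perp b,\quad\|v\|\leq\varepsilon .
\]
They satisfy $\|a-b\|\leq2\varepsilon$.

Let $q\in\partial B$. By maximality there is a marked point $b$ such that
\[
q=e^{it}\sqrt{1-\|v'\|^2}\,b+v',\qquad v'\perp b,\quad\|v'\|\leq\varepsilon,\quad|t|\leq\pi/m\leq\rho/8.
\]
For every candidate $a$ of $b$ we then have $|\langle q,a\rangle-e^{it}|\leq2\varepsilon^2$. Hence $|1-\langle q,a\rangle|\leq\rho/2$ and $1-|\langle q,a\rangle|^2\leq4\varepsilon^2\leq\delta^2/8$. By Corollary \ref{cap}, $q$ is interior to $\hull(B\cup B(a,\rho))$.

Transfer the marked points and their candidates to each of the $J$ spheres by translation. Select one candidate for each marked point, in any way, and let $K$ be the union of the balls of radius $\rho$ about the selected points. We have just seen that $Z\subset\Int\hull(K\cup Z)$. So $Z\subset\hull(K)$ by Lemma \ref{discard}.

It remains to make a selection with mutual distances at least $d$. By comparison of volumes, a ball of radius $5\varepsilon$ meets at most $11^{2n}$ of the circles on each sphere. It contains at most $1+5\varepsilon m\leq14\,\delta/\rho$ marked points of each circle. So it contains at most
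\[
M:=14\cdot11^{2n}J\delta/\rho
\]
marked points in all.

We select the candidates one at a time. When we come to a marked point $b$, an earlier selection can be within distance $d\leq\varepsilon$ of a candidate of $b$ only if its own marked point is within $5\varepsilon$ of $b$. There are at most $M$ such selections. Each of them excludes only parameters $v$ in a ball of radius $d$, since $v$ is an orthogonal projection of the candidate. The parameter $v$ ranges over a ball of radius $\varepsilon$ and real dimension $2n-2$. Since $(14\cdot11^{2n})^{1/(2n-2)}\leq121\sqrt{14}<500$, we have $Md^{2n-2}<\varepsilon^{2n-2}$. So some candidate of $b$ is still available.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(2)]
Apply Proposition \ref{cover} with $Z=B$. We have $\rho/\delta\geq\sqrt\rho$ and $2n-2\geq n$. Hence, if $n\geq\log(1/\rho)$,
\[
(\rho/\delta)^{1/(2n-2)}\geq\rho^{1/(2n)}\geq e^{-1/2}>1/2. \qedhere
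\]
\end{proof}

\section{Embedding separated balls into chains of Stein sets}\label{chains}

We use the following case of the theorem of Docquier and Grauert \cite{DG} on semicontinuous holomorphic extension; see also \cite[Section 4]{ABW2}.

\begin{theorem}[Docquier--Grauert]\label{DG}
Let $(\Omega_t)_{a\leq t\leq b}$ be an increasing family of nonempty pseudoconvex open subsets of $\C^n$, not necessarily connected. Assume that
\[
\Omega_t=\bigcup_{t'<t}\Omega_{t'}\quad\hbox{for } t>a,\qquad \Omega_t=\Int\bigcap_{t'>t}\Omega_{t'}\quad\hbox{for } t<b.
\]
Then $\Omega_a$ is Runge in $\Omega_b$.
\end{theorem}

We also need three standard facts, for which see \cite{Stout}. The interior of a polynomially convex compact set is pseudoconvex. Taking hulls commutes with decreasing intersections of compact sets. By Kallin's lemma, the union of two closed balls with disjoint interiors is polynomially convex.

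\begin{proof}[Proof of Theorem \ref{sharp}(1)]
After a translation we may assume that $1\leq\|a_j\|\leq3$ for all $j$. Let $C_j:=B(a_j,2\rho)$. For $1/2\leq t\leq4$ put
\[
Y_{j,t}:=\hull(B(0,t)\cup C_j),\qquad Y_t:=\bigcup_jY_{j,t},\qquad\Omega_t:=\Int Y_t .
\]
We claim that, if $\rho_0$ is small enough,
\begin{equation}\label{local}
Y_{j,t}\setminus B(0,t)\subset B(a_j,9\delta).
\end{equation}
This is clear if $C_j\subset B(0,t)$, or if the two balls have disjoint interiors. Otherwise we rescale by $1/t$ and apply Proposition \ref{web}(3) with $r=2\rho/t\leq4\rho$. It bounds the distance from $a_j$ by
\[
4\rho+\sqrt{\frac{16\pi\rho}{\log(1/(4\rho))}},
\]
which is less than $9\delta$ for small $\rho$.

The balls $B(a_j,9\delta)$ are pairwise disjoint. By \eqref{local}, each point of $\C^n$ therefore has a neighbourhood in which $Y_t$ coincides with $Y_{j,t}$, for one index $j$ and all $t$. Since pseudoconvexity is a local property, $\Omega_t$ is pseudoconvex. Moreover $Y_t=\bigcap_{t'>t}Y_{t'}$, which gives the second condition in Theorem \ref{DG}.

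For the first condition it suffices to show that every $q\in\Int Y_{j,t}$ lies in $\Int Y_{j,t'}$ for some $t'<t$. If $B(0,t)$ and $C_j$ have disjoint interiors, then $Y_{j,t}$ is their union and this is clear. Otherwise, let $h$ be a homothety about a common interior point, with ratio less than $1$ and so close to $1$ that $q\in h(\Int Y_{j,t})$. Then $h(B(0,t)\cup C_j)\subset B(0,t')\cup C_j$ for some $t'<t$. Hence $h(Y_{j,t})\subset Y_{j,t'}$, as required.

By Theorem \ref{DG}, $\Omega_{1/2}$ is Runge in the ball $\Omega_4=\Int B(0,4)$, and so in $\C^n$. Its components are the open balls $\Int B(0,1/2)$ and $\Int C_j$. The set $\bigcup_jB(a_j,r_j)$ is holomorphically convex in $\Omega_{1/2}$, and is therefore polynomially convex.
\end{proof}

\section{Remarks and Examples}\label{examples}

The hull of finitely many disjoint congruent balls can approximate any polynomial hull.

\begin{example}
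Let $n\geq2$, let $P\subset\C^n$ be compact, let $U$ be a neighbourhood of $P$, and let $\lambda>1$. Cover $P$ by finitely many congruent closed balls contained in the interior of $U$, rescale them to radius $1$, and apply Proposition \ref{cover} with $\rho$ small. We obtain finitely many congruent closed balls in $U$ whose union $K$ satisfies $P\subset\hull(K)$. They remain pairwise disjoint when their radii are multiplied by $\lambda$. As $U$ shrinks to $P$, the sets $\hull(K)$ converge to $\hull(P)$ in the Hausdorff metric.
\end{example}

In particular, no other choice of shape gives a positive answer to Q1.

\begin{example}
Let $n\geq 2$ and let $T\subset\C^n$ be a compact set with nonempty interior. After a translation, $B(0,r)\subset T\subset B(0,\lambda r)$ for some $r>0$ and $\lambda\geq1$. Take the points $a_j$ of Theorem \ref{sharp}(2), with $\rho$ so small that $d>2\lambda\rho$. The sets $a_j+(\rho/r)T$ are pairwise disjoint, and the hull of their union contains the connected set $B$, which lies in none of them. Rescaling, we find finitely many pairwise disjoint translates of $T$ whose union is not polynomially convex.
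\end{example}

The critical radius argument of \cite[Section 4]{ABW} produces a Runge domain whose closure is not polynomially convex. It can now be applied to round balls.

\begin{example}
For $0<\mu\leq1$, let $K_\mu$ be obtained from the twenty balls of Theorem \ref{main} by multiplying all radii by $\mu$. Let $I$ be the set of those $\mu$ for which $K_\mu$ is polynomially convex. It contains all small $\mu$, because some linear function separates the centres, and $1\notin I$.

If $\mu\in I$, then $K_\mu$ has a Stein Runge neighbourhood contained in $\Int K_1$. Every $K_\nu$ contained in this neighbourhood is holomorphically convex there, so $\nu\in I$. Hence $I=(0,\vartheta)$ for some $\vartheta\leq1$. Thus $K_\vartheta$ is a union of twenty pairwise disjoint closed balls which is not polynomially convex, although its interior is Runge.
\end{example}

\begin{remark}\label{open}
Let $N_0$ be the least number of pairwise disjoint closed balls, in any dimension, whose union is not polynomially convex. Kallin's theorem and Theorem \ref{main} give $4\leq N_0\leq20$. We do not know whether $N_0=4$. Nor do we know the sharp form of Theorem \ref{sharp} in a fixed dimension. For $n=2$ it places the critical distance between $\rho^{3/4}$ and $\rho^{1/2}$, up to constant and logarithmic factors.
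\end{remark}

\begin{thebibliography}{99}

\bibitem{ABW} L. Arosio, F. Bracci, E. F. Wold, {\sl Embedding univalent functions in filtering Loewner chains in higher dimension}. Proc. Amer. Math. Soc. 143 (2015), 1627--1634.

\bibitem{ABW2} L. Arosio, F. Bracci, E. F. Wold, {\sl Solving the Loewner PDE in complete hyperbolic starlike domains of $\C^N$}. Adv. Math. 242 (2013), 209--216.

\bibitem{DG} F. Docquier, H. Grauert, {\sl Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}. Math. Ann. 140 (1960), 94--123.

\bibitem{Kallin} E. Kallin, {\sl Polynomial convexity: the three spheres problem}. Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, Berlin, 1965, 301--304.

\bibitem{Kh} G. Khudaiberganov, {\sl Polynomial and rational convexity of the union of compacta in $\C^n$}. Izv. Vyssh. Uchebn. Zaved. Mat. (1987), no. 2, 70--74.

\bibitem{KK} A. M. Kytmanov, G. Khudaiberganov, {\sl An example of a nonpolynomially convex compact set consisting of three nonintersecting ellipsoids}. Sibirsk. Mat. Zh. 25 (1984), no. 5, 196--198.

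\bibitem{Nem} S. Nemirovski, {\sl Finite unions of balls in $\C^n$ are rationally convex}. Russian Math. Surveys 63 (2008), 381--382.

\bibitem{Rosay} J.-P. Rosay, {\sl The polynomial hull of nonconnected tube domains, and an example of E. Kallin}. Bull. London Math. Soc. 21 (1989), 73--78.

\bibitem{SC} M. M. Smirnov, E. M. Chirka, {\sl Polynomial convexity of some sets in $\C^n$}. Mat. Zametki 50 (1991), no. 5, 81--89.

\bibitem{Stout} E. L. Stout, {\sl Polynomial Convexity}. Progress in Mathematics 261, Birkh\"auser, Boston, 2007.

\end{thebibliography}

\end{document}
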